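\documentclass[11pt,centertags,a4paper,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem*{conjecture*}{Conjecture}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pj}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Hb}{H_{\mathrm{b}}}
\newcommand{\Hc}{H_{\mathrm{c}}}
\newcommand{\Hcb}{H_{\mathrm{cb}}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\Aut}{Aut}
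\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Rigidity in bounded cohomology and Lie groups made discrete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the bounded cohomology of linear groups over arbitrary fields, in all degrees of the stable range. For $\SL_n(\C)$ with the discrete topology, we prove that the Gromov seminorm on homology in degree at most $n+1$ is computed by continuous bounded cocycles twisted by field automorphisms. In these degrees, every bounded characteristic class of flat bundles is therefore a limit of polynomials in the conjugates of the Borel classes. The main step is a proof of the rigidity conjecture, and of its analogue in higher degrees, modulo classes of seminorm zero. In positive characteristic, we show that the stable bounded cohomology of $\GL_n$ vanishes over every field and over every finitely generated commutative ring.
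\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and statement of the results}

A characteristic class of flat bundles that is represented by a bounded cocycle yields a Milnor--Wood inequality. Gromov \cite{Gromov} proved that primary classes have this property, and Dupont \cite{Dupont} studied the question for the continuous cohomology of a semisimple Lie group $G$ with finite center. Monod \cite{MonodICM} asked, more precisely, whether the comparison map $\Hcb^\bullet(G;\R)\to\Hc^\bullet(G;\R)$ is an isomorphism. This problem has been treated in degree $2$ in \cite{BM99}, in degree $3$ in \cite{Bloch,BM02,BBI,DlCM}, in degree $4$ in \cite{HartnickOtt,BucherSavini,GCQ}, and for cup products of arbitrary degree by Ott \cite{Ott}. Monod also related the bounded cohomology of arithmetic groups to the continuous theory, and proved vanishing over non-Archimedean local fields \cite{MonodCrelle,MonodFlat}.

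All of this work depends on local compactness and on the measurability of cocycles. A general characteristic class of flat $G$-bundles is, however, a cohomology class of the discrete group $G^\delta$ underlying $G$. The cohomology of $G^\delta$ is far larger than $\Hc^\bullet(G;\R)$ and is mostly unknown \cite{Milnor}. For $G=\SL_n(\C)$ it has bounded classes that are not continuous, because any class may be twisted by an automorphism of the field $\C$.

\medskip

The purpose of this article is to determine all bounded characteristic classes in the stable range. The difficulty is already visible in degree $3$, where the homology of $G^\delta$ is the subject of a well-known conjecture.

\begin{conjecture*}[Rigidity, see \cite{SuslinICM,DupontBook}]
The map $H_3(\SL_2(\Qbar);\Q)\to H_3(\SL_2(\C)^\delta;\Q)$ is surjective.
\end{conjecture*}

We will see that this holds modulo classes of Gromov seminorm zero. In that form it remains true in higher degrees, although the homology itself then contains many transcendental classes. The outcome is an exact formula for the seminorm. To state it, note that a tuple $\sigma=(\sigma_1,\ldots,\sigma_r)$ of automorphisms of $\C$ defines a homomorphism $\sigma\colon\SL_n(\C)^\delta\to\SL_n(\C)^r$.

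\begin{theorem}\label{thm:Norm}
Let $G=\SL_n(\C)$ and $1\le q\le n+1$. The Gromov seminorm of every class $\alpha\in H_q(G^\delta;\R)$ is given by
\begin{equation}\label{eqn:Norm}\tag{1}
\|\alpha\|_1=\sup\,\langle\sigma^*c,\alpha\rangle,
\end{equation}
where the supremum is taken over all $r\ge1$, all $\sigma\in\Aut(\C)^r$, and all continuous bounded classes $c\in\Hcb^q(G^r;\R)$ with $\|c\|_\infty\le1$.
\end{theorem}

Recall that $\Hc^\bullet(G;\R)$ is the exterior algebra on the Borel classes, which have degrees $3,5,\ldots,2n-1$. We give $H^q(G^\delta;\R)$ the topology of pointwise convergence on homology.

\begin{corollary}\label{cor:Classes}
Let $G=\SL_n(\C)$ and $1\le q\le n+1$. A class in $H^q(G^\delta;\R)$ is represented by a cocycle of supremum norm at most $1$ if and only if it lies in the closure of the set of classes $\sigma^*c$ occurring in \eqref{eqn:Norm}. In particular, every bounded class is a limit of polynomials in the $\Aut(\C)$-conjugates of the Borel classes.
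\end{corollary}

For instance, if $n\ge3$ there is no non-zero bounded characteristic class of degree $4$. In degree $3$ the answer is also explicit. Let $\vol\in\Hc^3(\SL_2(\C);\R)$ be the hyperbolic volume class, and let $v_3$ be the volume of the regular ideal tetrahedron. A function or measure on $\Gal(\Qbar/\Q)$ is called \emph{odd} if left translation by complex conjugation changes its sign.

\begin{corollary}\label{cor:Three}
For every $\alpha\in H_3(\SL_2(\C)^\delta;\R)$,
\[
\|\alpha\|_1=\frac{1}{v_3}\,\max_{\sigma\in\Aut(\C)}|\langle\sigma^*\vol,\alpha\rangle|.
\]
The class $\sigma^*\vol$ depends only on $\sigma|_{\Qbar}$. The map $\mu\mapsto\int\sigma^*\vol\,d\mu(\sigma)$ is a bijection from the odd signed Radon measures on $\Gal(\Qbar/\Q)$ onto the bounded classes in $H^3(\SL_2(\C)^\delta;\R)$.
\end{corollary}

This is a counterpart, without any measurability assumption, of Bloch's characterization of the dilogarithm \cite{Bloch}.

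\medskip

The main ingredient in Theorem \ref{thm:Norm} is the following rigidity theorem. It applies to arbitrary fields of characteristic zero, such as $\R$, $\Q_p$ or $\Q(t)$.

\begin{theorem}\label{thm:Rigidity}
Let $k$ be a field of characteristic zero, let $k_0\subset k$ be the subfield of algebraic numbers, and let $1\le q\le n+1$. Every class in $H_q(\GL_n(k);\R)$ is the sum of a class from $H_q(\GL_n(k_0);\R)$ and a class of Gromov seminorm zero.
\end{theorem}

The analogue for real and complex symplectic and split orthogonal groups is Proposition \ref{prop:Classical}. The geometry in the proof is that of Suslin's rigidity theorem for $K$-theory with finite coefficients \cite{Suslin83}: specialization of a class along a curve factors through a generalized Jacobian. Suslin then uses that the Jacobian is divisible, which gives no information with real coefficients. We use instead that it is of finite type. All multiples of a given divisor class then lie in a single algebraic family, and we show that the seminorm is bounded on such a family.

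\medskip

In positive characteristic we can control bounded cohomology itself, and not only its image in ordinary cohomology.

\begin{theorem}\label{thm:Vanishing}
Let $p$ be a prime and $q\ge1$.
\begin{enumerate}[label=(\roman*),leftmargin=1cm,topsep=0.5ex,itemsep=0.5ex]
\item For every $n$ there exists $N\ge n$ such that the restriction map
\[
\Hb^q(\GL_N(R);\R)\to\Hb^q(\GL_n(R);\R)
\]
is zero for every commutative $\F_p$-algebra $R$.
\item If $k$ is a field of characteristic $p$, then $\Hb^q(\GL_n(k);\R)=0$ for all $n\ge q$.
\item If $R$ is a commutative $\F_p$-algebra of finite Bass stable rank, then $\Hb^q(\GL_n(R);\R)=0$ for all sufficiently large $n$.
\end{enumerate}
\end{theorem}

Part (iii) covers all finitely generated $R$, and in particular the groups $\GL_n(\F_p[x_1,\ldots,x_d])$. The closest earlier results known to us are Monod's theorems for arithmetic groups \cite{MonodCrelle,MonodFlat}, which concern transcendence degree one, and Mimura's theorem on quasi-morphisms over Euclidean rings \cite{Mimura}. Stability for $\Hb^q(\GL_n(R);\R)$ is due to Kastenholz and Sroka \cite{KS}, and part (iii) computes the stable value. The union $\GL(R)$ is boundedly acyclic for every ring \cite{CFLM}, but this does not determine the stable value. For $R=\C$, the Borel class of degree $3$ is bounded on each $\GL_n(\C)$, with norm tending to infinity \cite{BBI}.

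The proof of Theorem \ref{thm:Vanishing} borrows from $K$-theory the identification of the Frobenius map with an Adams operation \cite{Hiller,Kratzer}. This forces the Frobenius map to have eigenvalues $p,p^2,\ldots$, while its norm on bounded cochains is at most $1$.

\medskip

Our results have three limitations. We prove nothing outside the stated ranges of degrees. We do not decide the rigidity conjecture itself, since a class of seminorm zero need not vanish. Finally, in characteristic zero we describe only the image of the comparison map of $G^\delta$. Its kernel is non-zero already for $\SL_2(\C)$ in degree $3$ (see Section \ref{subsec:Corollaries}).

\medskip

Section \ref{sec:Homology} recalls the facts about seminorms and stable homology that we need. In Section \ref{sec:Families} we study algebraic families of homology classes and prove Theorem \ref{thm:Rigidity}. Section \ref{sec:NumberFields} computes the seminorm over number fields, which leads to Theorem \ref{thm:Norm} and its corollaries. Section \ref{sec:Frobenius} contains the proof of Theorem \ref{thm:Vanishing}.

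\section{Homology}
\label{sec:Homology}

\subsection{The Gromov seminorm}

From now on all homology and cohomology has trivial real coefficients, and groups are discrete unless they appear in $\Hc^\bullet$ or $\Hcb^\bullet$. The \emph{Gromov seminorm} $\|\alpha\|_1$ of a class $\alpha\in H_q(\Gamma)$ is the infimum of the $\ell^1$-norms of the bar cycles representing it. Homomorphisms do not increase it. We call $\alpha$ \emph{null} if $\|\alpha\|_1=0$.

We will use two standard facts \cite{Gromov,Frigerio}. The first is the duality principle
\begin{equation}\label{eqn:Duality}
\|\alpha\|_1=\sup\{\langle c,\alpha\rangle : c\in\Hb^q(\Gamma),\ \|c\|_\infty\le1\}.
\end{equation}
The second is the mapping theorem: an epimorphism with amenable kernel induces an isometric isomorphism in bounded cohomology. In particular, an epimorphism with finite kernel induces an isometric isomorphism in homology.

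\subsection{Stable homology}
\label{subsec:Stable}

For a commutative ring $A$ put $\GL(A)=\bigcup_n\GL_n(A)$. Block sum makes $H_\bullet(\GL(A))$ a graded commutative algebra, naturally in $A$. By the Milnor--Moore theorem \cite{MilnorMoore}, applied to $B\GL(A)^+$, this algebra is generated by the images of the Hurewicz maps
\[
h\colon K_j(A)\to H_j(\GL(A))\qquad(j\ge1).
\]
Let $S_q(A)\subset H_q(\GL(A))$ be the span of the classes $h(\{a_1,\ldots,a_q\})$, where $\{a_1,\ldots,a_q\}\in K_q(A)$ is the product of the units $a_1,\ldots,a_q\in A^\times$.

\begin{proposition}\label{prop:Stability}
Let $F$ be an infinite field and $n\ge1$. The map $H_q(\GL_n(F))\to H_q(\GL(F))$ is bijective for $q\le n$. For $q=n+1$ it is injective, and $S_q(F)$ is a complement of its image.
\end{proposition}

\begin{proof}
Suslin \cite{Suslin84} proves the first statement. He also identifies the cokernel of $H_q(\GL_{q-1}(F);\Z)\to H_q(\GL(F);\Z)$ with the Milnor group $K^M_q(F)$, in such a way that $h(\{a_1,\ldots,a_q\})$ maps to $\pm(q-1)!\,\{a_1,\ldots,a_q\}$. Since $S_q(F)$ is a quotient of $K_q^M(F)\otimes\R$, it is a complement. Injectivity for $q=n+1$, with coefficients in a field of characteristic zero, is a theorem of Galatius, Kupers and Randal-Williams \cite{GKRW}.
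\end{proof}

For $q\le n+1$ we thus obtain a left inverse
\[
\pi\colon H_q(\GL(F))\to H_q(\GL_n(F))
\]
of the stabilization map. It is the inverse if $q\le n$, and the projection along $S_q(F)$ if $q=n+1$. It commutes with extensions of infinite fields.

\section{Algebraic families}
\label{sec:Families}

Throughout this section $k$ is a field of characteristic zero.

\subsection{Confined classes}

A \emph{family} of degree $q$ is a class $\xi\in H_q(\GL(B))$, where $B$ is a finitely generated commutative $k$-algebra. Its \emph{members} are the classes $y_*\xi\in H_q(\GL(k))$, where $y\colon B\to k$ runs through the $k$-algebra homomorphisms.

\begin{lemma}\label{lemma:Bounded}
Let $q\le n+1$. For every family $\xi$ of degree $q$ we have $\sup_y\|\pi(y_*\xi)\|_1<\infty$, where the seminorm is taken in $H_q(\GL_n(k))$.
\end{lemma}

\begin{proof}
We use Noetherian induction on $B$. Every $y$ factors through one of the finitely many quotients of $B$ by a minimal prime, so we may assume that $B$ is a domain. Let $F$ be its field of fractions. By Proposition \ref{prop:Stability}, over $F$ we can write
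\[
\xi=\xi'+s,\qquad \xi'\in H_q(\GL_n(F)),\quad s\in S_q(F),
\]
with $s=0$ if $q\le n$. Homology commutes with directed unions. Hence $\xi'$ and $s$ are defined, and this identity holds, over $B[1/b]$ for some $b\neq0$.

If $y(b)\ne0$, then $y$ extends to $B[1/b]$ and $y_*s\in S_q(k)$. Therefore $\pi(y_*\xi)=y_*\xi'$, and the seminorm of this class is at most that of $\xi'$ in $H_q(\GL_n(B[1/b]))$. The remaining homomorphisms $y$ factor through $B/(b)$, to which the induction hypothesis applies.
\end{proof}

\begin{definition}
A class $\beta\in H_q(\GL(k))$ is called \emph{confined} if the classes $\beta,2\beta,3\beta,\ldots$ are all members of one family.
\end{definition}

\begin{lemma}\label{lemma:Confined}
Let $\beta\in H_q(\GL(k))$ be confined.
\begin{enumerate}[label=(\roman*),leftmargin=1cm,topsep=0.5ex,itemsep=0.5ex]
\item The product $\beta\gamma$ is confined for every homogeneous $\gamma\in H_\bullet(\GL(k))$.
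\item If $q\le n+1$, then $\pi(\beta)\in H_q(\GL_n(k))$ is null.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi$ be a family containing all $m\beta$. Regarding $\gamma$ as a class over $B$, we have $y_*(\xi\gamma)=(y_*\xi)\gamma$, which proves (i). By Lemma \ref{lemma:Bounded} the numbers $m\|\pi(\beta)\|_1$ are bounded, which proves (ii).
\end{proof}

\subsection{Divisors on curves}
\label{subsec:Divisors}

Let $C$ be a smooth projective geometrically connected curve of genus $g$ over $k$. Let $U=\Spec A$ be a non-empty affine open subset, and regard $S=C\setminus U$ as a reduced divisor. Fix $x\in K_j(A)$ with $j\ge1$.

For an effective divisor $D$ on $U$, the assignment $M\mapsto M\otimes_A\Oc_D$ is an exact functor from finitely generated projective $A$-modules to finite-dimensional $k$-vector spaces. We denote the image of $x$ under this functor by
\[
x(D)\in K_j(k).
\]
The construction commutes with extension of the ground field. If $D$ is a rational point, then $x(D)$ is the specialization of $x$ at that point. The first two parts of the next lemma are the reciprocity law used in \cite{Suslin83}.

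\begin{lemma}\label{lemma:Divisors}
The elements $x(D)$ have the following properties.
\begin{enumerate}[label=(\roman*),leftmargin=1cm,topsep=0.5ex,itemsep=0.5ex]
\item We have $x(D+D')=x(D)+x(D')$. Hence $x(Z)$ is defined for every divisor $Z$ on $U$.
\item If $f\in k(C)$ is regular and equal to $1$ along $S$, then $x(\dv f)=0$.
\item For each $d\ge1$, the classes $h(x(D))$ with $D$ effective of degree $d$ are members of one family.
\end{enumerate}
\end{lemma}

\begin{proof}
Line bundles on the finite scheme $D$ are trivial, so there is an exact sequence of $A$-modules $0\to\Oc_D\to\Oc_{D+D'}\to\Oc_{D'}\to0$. Thus (i) follows from Quillen's additivity theorem \cite{Quillen}.

For (ii) we may assume that $f$ is not constant. Then $f\colon C\to\Pj^1$ is finite and flat. Write $\Pj^1\setminus\{1\}=\Spec k[t]$. The preimage of this open set is an affine open subset $\Spec A'$ of $U$, and $A'$ is a finitely generated projective $k[t]$-module. The functor $M\mapsto M\otimes_AA'$ therefore sends $x$ to an element of $K_j(k[t])$. Its specializations at the points $0,\infty\in\Pj^1$ are $x(f^*0)$ and $x(f^*\infty)$. They agree because $K_j(k[t])=K_j(k)$ \cite{Quillen}.

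For (iii) let $\Spec B$ be the $d$-th symmetric power of $U$. There is a universal divisor $\mathcal{D}\subset U\times\Spec B$, finite and flat over $B$, whose fibers over the $k$-points are the effective divisors of degree $d$ on $U$ \cite[Sec.\,3]{Milne}. The functor $M\mapsto M\otimes_A\Oc_{\mathcal{D}}$ sends $x$ to an element of $K_j(B)$, and its Hurewicz image is the required family.
\end{proof}

\begin{proposition}\label{prop:DegreeZero}
If $Z$ is a divisor of degree zero on $U$, then $h(x(Z))$ is confined.
\end{proposition}

\begin{proof}
Fix an effective divisor $E$ on $U$ of degree $d\ge2g+\deg S$, and let $m\ge1$. The divisor $mZ+E-S$ has degree greater than $2g-2$, so $H^1(C,\Oc(mZ+E-S))=0$. Since $mZ+E$ is disjoint from $S$, the restriction map
\[
H^0(C,\Oc(mZ+E))\to H^0(S,\Oc_S)
\]
is defined and surjective. Let $f_m$ be a preimage of $1$. Then $D_m=\dv f_m+mZ+E$ is an effective divisor of degree $d$ on $U$. Lemma \ref{lemma:Divisors}\,(i, ii) gives
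\[
m\cdot h(x(Z))=h(x(D_m))-h(x(E)).
\]
The degree $d$ does not depend on $m$. Hence all these classes are members of the family obtained from that of Lemma \ref{lemma:Divisors}\,(iii) by subtracting the constant class $h(x(E))$.
\end{proof}

\subsection{Reduction to algebraic numbers}

\begin{proposition}\label{prop:Reduction}
Let $j\ge1$. For every $x\in K_j(k)$, the class $h(x)$ is a linear combination of confined classes and of classes from $h(K_j(k_0))$.
\end{proposition}

\begin{proof}
Since $K$-theory commutes with directed unions, $x$ comes from a subfield $F'\subset k$ that has finite transcendence degree $\ell$ over $\Q$ and is algebraically closed in $k$. We argue by induction on $\ell$. If $\ell=0$, then $F'=k_0$ and there is nothing to prove.

\medskip

\noindent\textbf{Step 1.} Let $\ell\ge1$. We spread $x$ out over a curve.

\medskip

Choose a subfield $F\subset F'$ of transcendence degree $\ell-1$ that is algebraically closed in $k$. Then $x$ is the image of some $\tilde x\in K_j(A)$, where $A\subset F'$ is a finitely generated $F$-algebra of dimension one. After inverting an element we may assume that $U=\Spec A$ is smooth. It is geometrically connected because $F$ is algebraically closed in its function field.

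\medskip

\noindent\textbf{Step 2.} We compare the generic point of $U$ with a closed point.

\medskip

Let $P\in U$ be a closed point, of degree $e$, and let $P_k$ be the corresponding divisor on the curve $U_k$ over $k$. The inclusion $A\subset k$ defines a rational point $\eta$ of $U_k$, and the pullback of $\tilde x$ to $U_k$ specializes to $x$ at $\eta$. Proposition \ref{prop:DegreeZero}, applied to $Z=e\eta-P_k$, shows that
\[
e\cdot h(x)-h(\tilde x(P_k))
\]
is confined. The element $\tilde x(P_k)$ is the image of $\tilde x(P)\in K_j(F)$, to which the induction hypothesis applies.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Rigidity}}
\label{subsec:ProofRigidity}

Let $\alpha\in H_q(\GL_n(k))$, and let $\beta$ be its image in $H_q(\GL(k))$. By Section \ref{subsec:Stable}, the class $\beta$ is a polynomial in classes $h(x)$. Using Proposition \ref{prop:Reduction} and Lemma \ref{lemma:Confined}\,(i) we can write
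\[
\beta=\beta_0+\beta_1+\cdots+\beta_s,
\]
where $\beta_0$ comes from $H_q(\GL(k_0))$ and $\beta_1,\ldots,\beta_s$ are confined. Now $\alpha=\pi(\beta)$. The class $\pi(\beta_0)$ comes from $H_q(\GL_n(k_0))$, and the classes $\pi(\beta_1),\ldots,\pi(\beta_s)$ are null by Lemma \ref{lemma:Confined}\,(ii). \qed

\subsection{Symplectic and orthogonal groups}

\begin{proposition}\label{prop:Classical}
Let $k=\R$ or $k=\C$, and let $G_n$ be $\mathrm{Sp}_{2n}$ or $\mathrm{O}_{n,n}$. If $n$ is sufficiently large in terms of $q$, then every class in $H_q(G_n(k))$ is the sum of a class from $H_q(G_n(k_0))$ and a null class.
\end{proposition}

\begin{proof}
For $n$ large in terms of $q$, the map $H_q(G_n(F))\to H_q(G_\infty(F))$ is bijective for all fields $F$ of characteristic zero \cite{MvdK}. Taking $\pi$ to be its inverse, Lemmas \ref{lemma:Bounded} and \ref{lemma:Confined} hold for $G_\infty$ with the same proofs.

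The algebra $H_\bullet(G_\infty(k))$ is generated by the Hurewicz images of the Hermitian $K$-groups $\pi_jBG_\infty(k)^+$. Let ${}_\varepsilon W_j(k)$ be the cokernel of the hyperbolic map from $K_j(k)$ to this group, where $\varepsilon=1$ in the orthogonal case and $\varepsilon=-1$ in the symplectic case. Karoubi \cite{Karoubi} gives natural isomorphisms ${}_\varepsilon W_{j+2}\otimes\Q\cong{}_{-\varepsilon}W_j\otimes\Q$. The groups ${}_\pm W_1(k)$ are finite, and the classical Witt groups ${}_\pm W_0$ are the same for $k_0$ and $k$. Hence $H_\bullet(G_\infty(k))$ is generated by classes from $G_\infty(k_0)$ and by the images of the classes $h(x)$, $x\in K_j(k)$, under the hyperbolic map $\GL\to G_\infty$. This map is natural in the ring, so it preserves confined classes. We conclude from Proposition \ref{prop:Reduction} as in Section \ref{subsec:ProofRigidity}.
\end{proof}

\section{Computation of the seminorm}
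\label{sec:NumberFields}

In this section $G=\SL_n(\C)$ with $n\ge2$.

\subsection{Number fields}
\label{subsec:NumberFields}

Let $F\subset\C$ be a totally imaginary number field. Choose embeddings $\sigma_1,\ldots,\sigma_r\colon F\to\C$, one for each Archimedean place, and let $\sigma\colon\SL_n(F)\to G^r$ be the resulting homomorphism. By a theorem of Borel and Yang \cite{BorelYang}, the map
\begin{equation}\label{eqn:BorelYang}
\sigma^*\colon\Hc^q(G^r)\to H^q(\SL_n(F))
\end{equation}
is an isomorphism for all $q$.

We also need the transfer for a cocompact lattice $\Gamma\subset G^r$, as in Gromov's proportionality principle (see \cite{Frigerio,MonodBook}). Choose a compactly supported continuous function $\chi\ge0$ on $G^r$ whose left $\Gamma$-translates sum to $1$. For an invariant cochain $u\colon\Gamma^{q+1}\to\R$ put
\[
(\tr u)(g_0,\ldots,g_q)=\int_{\Gamma\backslash G^r}\ \sum_{\gamma_0,\ldots,\gamma_q\in\Gamma}u(\gamma_0,\ldots,\gamma_q)\prod_{i=0}^q\chi(\gamma_i^{-1}gg_i)\,dg,
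\]
where $dg$ is the invariant probability measure. This is a cochain map that does not increase supremum norms. The induced map $\tr\colon H^q(\Gamma)\to\Hc^q(G^r)$ is a left inverse of restriction.

\begin{proposition}\label{prop:NumberFields}
Let $\alpha\in H_q(\SL_n(F))$, with $q$ arbitrary. There is a finite extension $F'\subset\C$ of $F$ such that the image of $\alpha$ in $H_q(\SL_n(F'))$ has seminorm at most
\[
\nu_F(\alpha)=\sup\{\langle\sigma^*c,\alpha\rangle : c\in\Hcb^q(G^r),\ \|c\|_\infty\le1\}.
\]
\end{proposition}

\begin{proof}
\noindent\textbf{Step 1.} We move $\alpha$ to a cocompact lattice.

\medskip

Let $\Delta$ be a central division algebra of degree $n$ over $F$, and let $\Gamma$ be the group of elements of reduced norm one in an order of $\Delta$. Isomorphisms $\Delta\otimes_{F,\sigma_i}\C\cong M_n(\C)$ realize $\Gamma$ as a cocompact lattice in $G^r$. In particular, $H_q(\Gamma)$ is finite-dimensional. We may therefore define $\alpha'\in H_q(\Gamma)$ by
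\[
\langle u,\alpha'\rangle=\langle\sigma^*\tr u,\alpha\rangle\qquad(u\in H^q(\Gamma)).
\]
Since the transfer does not increase norms, \eqref{eqn:Duality} gives $\|\alpha'\|_1\le\nu_F(\alpha)$. Moreover,
\begin{equation}\label{eqn:SamePeriods}
\langle c|_\Gamma,\alpha'\rangle=\langle\sigma^*c,\alpha\rangle\qquad(c\in\Hc^q(G^r)).
\end{equation}

\medskip

\noindent\textbf{Step 2.} Let $F'\subset\C$ be a finite extension of $F$ that splits $\Delta$, and let $\iota\colon\Gamma\to\SL_n(F')$ be the resulting embedding. We claim that $\iota_*\alpha'$ is the image of $\alpha$. Together with Step 1, this proves the proposition.

\medskip

Represent the Archimedean places of $F'$ by embeddings $\tau_1,\ldots,\tau_s$ such that each $\tau_l$ extends some $\sigma_{i(l)}$. Define $\phi\colon G^r\to G^s$ by $\phi(g)_l=g_{i(l)}$. Then $\tau=\phi\circ\sigma$ on $\SL_n(F)$. By the Skolem--Noether theorem, $\tau\circ\iota$ is conjugate in $G^s$ to $\phi|_\Gamma$. For every $c\in\Hc^q(G^s)$ we thus obtain from \eqref{eqn:SamePeriods} that
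\[
\langle\tau^*c,\iota_*\alpha'\rangle=\langle(\phi^*c)|_\Gamma,\alpha'\rangle=\langle\sigma^*\phi^*c,\alpha\rangle=\langle\tau^*c,\alpha\rangle.
\]
The claim follows from the surjectivity of \eqref{eqn:BorelYang} for the field $F'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Norm}}
\label{subsec:ProofNorm}

Denote the supremum in \eqref{eqn:Norm} by $\nu(\alpha)$. By \eqref{eqn:Duality} we have $\nu(\alpha)\le\|\alpha\|_1$.

For the converse, apply Theorem \ref{thm:Rigidity} to the image of $\alpha$ in $H_q(\GL_n(\C))$, and project to $\PGL_n(\C)$. Over $\C$ and over $\Qbar$, the map $\SL_n\to\PGL_n$ is surjective with finite kernel, so it is an isometric isomorphism in homology. It follows that
\begin{equation}\label{eqn:Decomposition}
\alpha=\alpha_0+\alpha_1,
\end{equation}
where $\alpha_1$ is null and $\alpha_0$ comes from $H_q(\SL_n(\Qbar))$. The class $\alpha_0$ is defined over a number field $F$, which we may take to be totally imaginary. Every embedding of $F$ extends to an automorphism of $\C$, and bounded classes vanish on $\alpha_1$. Hence Proposition \ref{prop:NumberFields} gives
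\[
\|\alpha\|_1=\|\alpha_0\|_1\le\nu_F(\alpha_0)\le\nu(\alpha),
\]
where both seminorms are taken in $H_q(G^\delta)$. \qed

\subsection{Proof of Corollary \ref{cor:Classes} and Corollary \ref{cor:Three}}
\label{subsec:Corollaries}

The classes $\sigma^*c$ in \eqref{eqn:Norm} form a convex set, as one sees by concatenating tuples of automorphisms. By the separation theorem and Theorem \ref{thm:Norm}, its closure consists of the classes $u$ with $\langle u,\alpha\rangle\le\|\alpha\|_1$ for all $\alpha$. By the Hahn--Banach theorem, these are exactly the classes that have a representative of norm at most $1$. This proves Corollary \ref{cor:Classes}.

\medskip

Now let $n=2$ and $q=3$. The class $\vol$ has a bounded representative of norm $v_3$, and none of smaller norm, since a closed hyperbolic $3$-manifold $M$ has simplicial volume $\vol(M)/v_3$ \cite{Gromov}. The image of any $c\in\Hcb^3(G^r)$ in $\Hc^3(G^r)$ has the form $\sum a_i\vol_i$, where $\vol_i$ is the volume class of the $i$-th factor. Map $G$ to $G^r$ by the identity in the factors with $a_i\ge0$, and by complex conjugation in the others. Then $\sum a_i\vol_i$ pulls back to $(\sum|a_i|)\vol$, so
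\[
\|c\|_\infty\ge v_3\sum|a_i|.
\]
Hence the supremum in \eqref{eqn:Norm} equals $v_3^{-1}\sup|f_\alpha|$, where $f_\alpha(\sigma)=\langle\sigma^*\vol,\alpha\rangle$.

By \eqref{eqn:Decomposition}, the value $f_\alpha(\sigma)$ depends only on the restriction of $\sigma$ to a number field. Thus $f_\alpha$ is a locally constant odd function on $\Gal(\Qbar/\Q)$, and the supremum is attained. Every such function occurs, by the injectivity of \eqref{eqn:BorelYang}. The separated completion of $H_3(G^\delta)$ is therefore the space of continuous odd functions. The bounded classes form its dual, which is the space of odd Radon measures. This proves Corollary \ref{cor:Three}. \qed

\medskip

We finally justify the remark in the introduction about the kernel of the comparison map. The group $\SL_2(\C)^\delta$ acts $3$-transitively on $\Pj^1(\C)$ with amenable stabilizers. Its third bounded cohomology is therefore the space of bounded invariant alternating $3$-cocycles on $\Pj^1(\C)$, with no coboundaries \cite{Frigerio}. Let $\sigma$ fix $\Qbar$ and send some non-real transcendental number $z$ to a real number. The volume cocycle and its twist by $\sigma$ differ on the ideal tetrahedron with cross ratio $z$. They thus define different bounded classes, which have the same image in ordinary cohomology by Corollary \ref{cor:Three}.

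\section{The Frobenius map}
\label{sec:Frobenius}

In this section $R$ is a commutative $\F_p$-algebra and $\Gamma_n=\GL_n(R)$.

\subsection{Products}

The following staircase argument is of the kind used by Matsumoto and Morita \cite{MM}.

\begin{lemma}\label{lemma:Products}
Let $q\ge1$, and assume that Theorem \ref{thm:Vanishing}\,(i) holds in the degrees $1,\ldots,q-1$. For every $M$ there is an integer $M^+\ge M$, independent of $R$, with the following property. If a class in $\Hb^q(\Gamma_{M^+}\times\Gamma_{M^+})$ vanishes on both factors, then it vanishes on $\Gamma_M\times\Gamma_M$.
\end{lemma}

\begin{proof}
Choose $M=m_1\le\cdots\le m_q=M^+$ such that $\Hb^b(\Gamma_{m_{b+1}})\to\Hb^b(\Gamma_{m_b})$ is zero for $1\le b<q$. Every bounded $b$-cocycle $z$ on $\Gamma_{m_{b+1}}$ then has a bounded primitive $w$ on $\Gamma_{m_b}$. By the open mapping theorem, applied to the Banach space of such pairs $(z,w)$, we can choose $w$ with norm at most a constant times that of $z$.

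The Eilenberg--Zilber maps and homotopies are given by finite universal formulas. Hence $\Hb^\bullet(\Gamma\times\Lambda)$ is naturally the cohomology of the total complex of the inhomogeneous double complex $\ell^\infty(\Gamma^a\times\Lambda^b)$. Take $\Gamma=\Lambda=\Gamma_{M^+}$, and represent the given class by a total cocycle $(c_{a,b})_{a+b=q}$. The component $c_{0,q}$ represents the restriction to the second factor. After subtracting a coboundary we may assume that it is zero.

Let $1\le b<q$, and suppose that with $\Lambda=\Gamma_{m_{b+1}}$ all components of second degree greater than $b$ vanish. Then $c_{q-b,b}$ is a uniformly bounded family of $b$-cocycles on $\Lambda$, indexed by $\Gamma^{q-b}$. These cocycles have uniformly bounded primitives on $\Gamma_{m_b}$. So after restricting to $\Lambda=\Gamma_{m_b}$ we can remove this component too.

We end with a cocycle for $\Gamma\times\Gamma_M$ whose only component is $c_{q,0}$. Its class is pulled back from $\Gamma$ and vanishes on $\Gamma$, so it is zero.
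\end{proof}

\subsection{Classes of representations}

Let $c\in\Hb^q(\Gamma_N)$ with $q\ge1$. By a \emph{representation of rank $d$} of a group $\Gamma$ we mean a homomorphism $\rho\colon\Gamma\to\Gamma_d$. If $d\le N$, we write $c(\rho)\in\Hb^q(\Gamma)$ for the pullback of $c$ along $\Gamma\to\Gamma_d\subset\Gamma_N$. This class is unchanged if we conjugate $\rho$ or add trivial summands, and it vanishes if $\rho$ is trivial.

\begin{lemma}\label{lemma:Derivation}
Under the assumption of Lemma \ref{lemma:Products}, for every $M$ there is an integer $N\ge2M^2$, independent of $R$, such that the following hold for all $c\in\Hb^q(\Gamma_N)$ and all representations $\rho_1,\rho_2$ of ranks $d_1,d_2\le M$.
\begin{enumerate}[label=(\roman*),leftmargin=1cm,topsep=0.5ex,itemsep=0.5ex]
\item If $\rho$ is block triangular with diagonal blocks $\rho_1$ and $\rho_2$, then $c(\rho)=c(\rho_1)+c(\rho_2)$.
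\item We have $c(\rho_1\otimes\rho_2)=d_2\,c(\rho_1)+d_1\,c(\rho_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $L=M^+$, $L'=(L^2)^+$ and $N=2L'$.

\medskip

\noindent\textbf{Step 1.} We prove (i), even for ranks $d_1,d_2\le L^2$.

\medskip

The projection from the block triangular group to the block diagonal group has abelian kernel. By the mapping theorem it is an isomorphism in bounded cohomology, and the inverse is induced by the inclusion. Hence $c(\rho)=c(\rho_1\oplus\rho_2)$. Let $P_1,P_2$ be the two projections of $\Gamma_{L'}\times\Gamma_{L'}$. The class
\[
c(P_1\oplus P_2)-c(P_1)-c(P_2)
\]
vanishes on both factors, so it vanishes on $\Gamma_{L^2}\times\Gamma_{L^2}$ by Lemma \ref{lemma:Products}. Pulling back along $(\rho_1,\rho_2)$ gives (i).

\medskip

\noindent\textbf{Step 2.} We prove (ii).

\medskip

Now let $P_1,P_2$ be the projections of $\Gamma_L\times\Gamma_L$. On each factor, $P_1\otimes P_2$ is a sum of $L$ copies of the standard representation. By Step 1, the class
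\[
c(P_1\otimes P_2)-L\,c(P_1)-L\,c(P_2)
\]
vanishes on both factors, and hence on $\Gamma_M\times\Gamma_M$. Pull it back along $(\rho_1,\rho_2)$. Then $P_1\otimes P_2$ becomes the sum of $\rho_1\otimes\rho_2$, of $L-d_2$ copies of $\rho_1$, of $L-d_1$ copies of $\rho_2$, and of a trivial representation. Another application of Step 1 gives (ii).
\end{proof}

\subsection{The representation ring}

Let $\mathcal{R}$ be the Grothendieck ring of finite-dimensional representations of the algebraic group $\GL_n$ over $\F_p$. Characters identify $\mathcal{R}$ with the ring of symmetric integral Laurent polynomials in $x_1,\ldots,x_n$ \cite{Serre}. Let $I\subset\mathcal{R}$ be the ideal of elements of dimension zero. Let $V^{(j)}$ be the $j$-th Frobenius twist of the standard representation, and define integers $a_j$ by
\[
\sum_{j=0}^na_jX^j=\prod_{i=1}^n(X-p^i).
\]

\begin{lemma}\label{lemma:Identity}
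The element $\sum_{j=0}^na_j\bigl([V^{(j)}]-n\bigr)$ lies in $I^2$.
\end{lemma}

\begin{proof}
For $l\ge1$ put $s_l=\sum_i(x_i-1)^l\in I$. The elementary symmetric polynomials $e_1,\ldots,e_n$ in the variables $x_i-1$ also lie in $I$. For $l>n$, Newton's identity $s_l=\sum_{i=1}^n(-1)^{i-1}e_is_{l-i}$ shows that $s_l\in I^2$. The character of $V^{(j)}$ is $\sum_ix_i^{p^j}$, so
\[
[V^{(j)}]-n\equiv\sum_{l=1}^n\binom{p^j}{l}s_l\pmod{I^2}.
\]
For $1\le l\le n$, the polynomial $\binom{X}{l}$ is a rational linear combination of $X,\ldots,X^n$. Since $\sum_ja_jp^{ij}=0$ for $1\le i\le n$, we get $\sum_ja_j\binom{p^j}{l}=0$.
\end{proof}

\subsection{Stability over fields}

The next lemma adapts Monod's argument for local fields \cite{MonodStab}.

\begin{lemma}\label{lemma:BoundedStability}
Let $k$ be an infinite field. The restriction map $\Hb^q(\GL_{n+1}(k))\to\Hb^q(\GL_n(k))$ is bijective for $1\le q\le n$.
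\end{lemma}

\begin{proof}
Put $\Gamma=\GL_{n+1}(k)$, and let $X_a$ be the set of $(a+1)$-tuples of points in general position in $\Pj^n(k)$. The complex
\[
0\to\R\to\ell^\infty(X_0)\to\ell^\infty(X_1)\to\cdots
\]
has a bounded contracting homotopy, given by the limit in the first variable along an ultrafilter that contains the complements of all hyperplanes. The alternating functions $A^a\subset\ell^\infty(X_a)$ form a direct summand of this complex. Hence there is a spectral sequence with $E_1^{a,b}=\Hb^b(\Gamma;A^a)$ that converges to $\Hb^{a+b}(\Gamma)$.

For $a\le n+1$ the group $\Gamma$ is transitive on $X_a$. By Shapiro's lemma \cite{MonodBook}, $\Hb^b(\Gamma;\ell^\infty(X_a))$ is the bounded cohomology of the stabilizer of the first $a+1$ points of the standard projective frame. For $a\le n$, this stabilizer is the semidirect product of a solvable normal subgroup with $\GL_{n-a}(k)$, so restriction to $\GL_{n-a}(k)$ is an isomorphism. For $a=n+1$ it is the center of $\Gamma$.

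If $1\le a\le n+1$, the transposition of the first two points is realized by a permutation matrix that commutes with $\GL_{n-a}(k)$, respectively with the center. It therefore acts trivially on $\Hb^b(\Gamma;\ell^\infty(X_a))$, and the alternating part $E_1^{a,b}$ vanishes. Consequently the edge map $\Hb^q(\Gamma)\to E_1^{0,q}=\Hb^q(\GL_n(k))$, which is the restriction map, is bijective for $q\le n$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Vanishing}}

We prove (i) by induction on $q$. Fix $n$, and assume that (i) holds in all positive degrees less than $q$.

\medskip

\noindent\textbf{Step 1.} We choose $N$.

\medskip

The ideal $I$ is spanned by the elements $[W]-\dim W$. Work in the free abelian group on the isomorphism classes of representations, and write $\mathbf{1}$ for the trivial one. By Lemma \ref{lemma:Identity}, the element $\sum_ja_j(V^{(j)}-n\mathbf{1})$ is an integral linear combination of finitely many elements of the forms
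\begin{equation}\label{eqn:Relations}
E-E'-E''\qquad\text{and}\qquad W_1\otimes W_2-d_2W_1-d_1W_2+d_1d_2\mathbf{1}.
\end{equation}
Here $0\to E'\to E\to E''\to0$ is exact and $d_i=\dim W_i$. Let $M\ge n$ bound the dimensions of all representations that occur, and let $N$ be as in Lemma \ref{lemma:Derivation}. It depends only on $n$, $q$ and $p$.

\medskip

\noindent\textbf{Step 2.} Let $c\in\Hb^q(\Gamma_N)$, and let $c_n$ be its restriction to $\Gamma_n$. Let $\Phi\colon\Gamma_n\to\Gamma_n$ be the homomorphism that raises each matrix entry to the $p$-th power. We claim that
\begin{equation}\label{eqn:Annihilated}
\prod_{i=1}^n(\Phi^*-p^i)\,c_n=0.
\end{equation}

\medskip

On $R$-points, an algebraic representation $W$ of dimension at most $N$ gives a representation of $\Gamma_n$, and hence a class $c(W)\in\Hb^q(\Gamma_n)$. By Lemma \ref{lemma:Derivation}, the linear extension of $W\mapsto c(W)$ annihilates the elements \eqref{eqn:Relations} chosen in Step 1. Hence $\sum_ja_j\,c(V^{(j)})=0$. This is the claim, because $c(V^{(j)})=(\Phi^*)^jc_n$.

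\medskip

\noindent\textbf{Step 3.} We conclude that $c_n=0$, which proves (i).

\medskip

On bounded cochains, $\Phi^*$ is a cochain map of norm at most $1$. For $i\ge1$, the series $-\sum_{m\ge0}p^{-i(m+1)}(\Phi^*)^m$ therefore converges to a cochain map that inverts $\Phi^*-p^i$. So each factor in \eqref{eqn:Annihilated} is invertible on $\Hb^q(\Gamma_n)$.

\medskip

\noindent\textbf{Step 4.} We deduce (ii) and (iii).

\medskip

By (i), the group $\Hb^q(\Gamma_n)$ vanishes as soon as the restriction maps from all $\Gamma_N$ with $N\ge n$ are surjective. For an infinite field and $n\ge q$, this is Lemma \ref{lemma:BoundedStability}. For a finite field the group $\Gamma_n$ is finite. This proves (ii). Kastenholz and Sroka \cite{KS} show that for a ring of finite Bass stable rank and fixed $q$, the map $\Hb^q(\Gamma_{n+1})\to\Hb^q(\Gamma_n)$ is an isomorphism for all sufficiently large $n$. This proves (iii). \qed

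\end{document}
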